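\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\NN}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\ccA}{\mathscr A}
\newcommand{\ccB}{\mathscr B}
\newcommand{\ccH}{\mathscr H}
\newcommand{\ccN}{\mathscr N}
\newcommand{\ccP}{\mathscr P}
\newcommand{\ccT}{\mathscr T}
\newcommand{\ccW}{\mathscr W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\gth}{\mathrm{girth}}
\let\eps=\varepsilon
\let\phi=\varphi
\setlist[enumerate]{label=\upshape(\alph*)}

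\begin{document}
\title{The Girth Transference Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every linear hypergraph $F$ we construct a hypergraph $H$ that is locally a
forest of copies of $F$ and whose edge colourings produce on these copies only
the statistics of random colourings of complete hypergraphs. In particular, the
Tur\'an density of $F$ is attained, up to an arbitrarily small error, by hosts of
the same girth as $F$. This strengthens the girth Ramsey theorem of Reiher and
R\"odl, gives a new proof of it, and yields its canonical version.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Colourings and densities}

Many theorems about complete graphs remain true in hosts that are very far from
being complete. A particularly demanding restriction is to forbid short cycles.
Our hypergraphs are $k$-uniform for some $k\ge2$. A \emph{$t$-cycle} consists of
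distinct edges $e_1,\dots,e_t$ and distinct vertices $v_i\in e_i\cap e_{i+1}$, with
indices modulo~$t$. We write $\gth(H)>g$ if $H$ has no $t$-cycle with
$2\le t\le g$, and call $H$ \emph{linear} if $\gth(H)>2$. Thus all graphs are linear.
The following is the girth Ramsey theorem~\cite{RR}.

\begin{thm}[Reiher and R\"odl]\label{thm:RR}
If $\gth(F)>g\ge 2$ and $r\in\NN$, then there is a hypergraph $H$ with $\gth(H)>g$
such that every $r$-colouring of its edges leaves some induced copy of $F$
monochromatic.
\end{thm}

It is natural to ask for the density theorem behind this colouring theorem. The
\emph{Tur\'an density} $\pi(F)$ is the limit, as $N\to\infty$, of the largest
proportion of the edges of~$K_N^{(k)}$ that an $F$-free hypergraph can have. For
graphs it equals $1-1/(\chi(F)-1)$, and for $k$-partite hypergraphs it vanishes. By
averaging, \emph{every} hypergraph $H$ has an $F$-free subhypergraph with at least
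$\pi(F)e(H)$ edges. The simplest form of our main result says that this bound is
asymptotically attained without creating any new short cycles.

\begin{thm}\label{thm:turan}
Let $\eps>0$ and let $F$ be a hypergraph with at least one edge and $\gth(F)>g\ge2$.
There is a hypergraph $H$ with $\gth(H)>g$ such that every set of at least
$(\pi(F)+\eps)e(H)$ edges of $H$ includes the edge set of an induced copy of $F$.
\end{thm}

For instance, if $F$ is a bipartite graph, then the monochromatic copy in
Theorem~\ref{thm:RR} can be found in the most frequent colour.

\subsection{Counting patterns}

Both theorems are instances of one principle, which describes all statistics of all
colourings of a suitable host. The local structure of this host is expressed by a
concept from~\cite{RR}.

\begin{dfn}\label{dfn:forest}
A family of copies of a linear hypergraph is a \emph{forest} if it can be listed in
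such a way that every copy meets the union of its predecessors either in at most one
vertex, or in an edge that it shares with one of them.
\end{dfn}

If $c$ colours the edges of $H$ and $\iota$ embeds $F$ into $H$, we call $c\circ\iota$
the \emph{pattern} of $\iota$. A random colouring of the complete $k$-uniform
hypergraph on $\NN$ is \emph{symmetric} if its distribution is invariant under all
permutations of $\NN$. It then has the same pattern distribution on every copy
of~$F$. Distances between distributions are always total variation distances.

\begin{thm}[Girth transference theorem]\label{thm:main}
Let $F$ be a linear hypergraph with at least one edge, let $n,r\ge2$, and let $\eps>0$.
There are a linear hypergraph $H$ and a family $\ccH$ of embeddings of $F$ onto induced
subhypergraphs of $H$ with the following properties.
\begin{enumerate}[label=\upshape(\roman*)]
\item\label{it:m1} Any $t\in[2,n]$ members of $\ccH$ form a forest together with at
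most $t-2$ further members. If $\gth(F)>g$, where $2\le g\le n$, then $(t-2)/(g-1)$
further members suffice and $\gth(H)>g$.
\item\label{it:m2} The distribution of a random edge of a random member of $\ccH$ is
within $\eps$ of the uniform distribution on $E(H)$.
\item\label{it:m3} For every $r$-colouring of $E(H)$, the distribution of the pattern
of a random member of $\ccH$ is within $\eps$ of the pattern distribution of some
symmetric random $r$-colouring.
\end{enumerate}
\end{thm}

Thus every linear inequality between pattern densities that holds asymptotically in
complete hypergraphs holds, up to a small error, in $\ccH$ as well. By Ramsey's theorem
a positive proportion of $\ccH$ is monochromatic, and this proportion is essentially at
least the Ramsey multiplicity constant of $F$. So we recover Theorem~\ref{thm:RR} and
its strong form concerning forests~\cite{RR}, neither of which is used in the proof.

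Since the theorem counts copies, it also reaches colourings with unboundedly many
colours. A colouring of an ordered $k$-uniform hypergraph is \emph{canonical} if there
is a set $I\subseteq[k]$ such that two edges have the same colour precisely when their
$i$-th vertices agree for all $i\in I$.

\begin{thm}\label{thm:canon}
For every ordered hypergraph $F$ with $\gth(F)>g\ge2$ there is an ordered hypergraph $H$
with $\gth(H)>g$ such that every colouring of $E(H)$, with any number of colours, is
canonical on some induced ordered copy of $F$.
\end{thm}

The existence of canonical Ramsey graphs of the right girth was recently anticipated by
Az\'ocar Carvajal, Basu, Reiher, R\"odl, Santos, and Schacht~\cite{ABRRSS}.

Let us compare these results with earlier work. Frankl and R\"odl~\cite{FR} found
$K_4$-free graphs in which any $\frac12+\eps$ of the edges contain a triangle. The
theorems of Conlon and Gowers~\cite{CG} and of Schacht~\cite{Sch} transfer Tur\'an's
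theorem to sparse random hypergraphs. They yield Theorem~\ref{thm:turan} when $F$ is so
sparse that the short cycles of the random host can be deleted cheaply, for example when
$F$ is a cycle. For a graph $F$ of average degree at least four, however, almost every
edge of the relevant random graph lies in many $4$-cycles, whatever the girth of $F$ may
be. The constructions in~\cite{NR87,RR}, on the other hand, are designed to produce one
monochromatic copy. To our knowledge Theorem~\ref{thm:turan} is new already for
$C_4$-free bipartite graphs. Our proof uses compactness and gives no bound on the size
of $H$.

\subsection*{Organisation} Section~\ref{sec:overview} is informal.
Sections~\ref{sec:girth} and~\ref{sec:mix} set up the statement that is proved by
induction in Sections~\ref{sec:base}\,--\,\ref{sec:ext}. The results announced above are
deduced in Section~\ref{sec:harvest}.

\section{Overview}\label{sec:overview}

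We call a system of copies \emph{mixing} if it satisfies a variant of~\ref{it:m3}. The
first task is to find a mixing system in a linear host, with no further local
requirements. If there were none, then minimax and a known Ramsey theorem would produce
a random colouring of the universal linear hypergraph that is invariant under its
automorphisms, but does not come from a complete hypergraph. The Cauchy--Schwarz
inequality rules this out.

Next we argue by induction on $n$, for all uniformities at once. We use the partite
construction of Ne\v{s}et\v{r}il and R\"odl~\cite{NR81} and two ideas
from~\cite{NR87,RR}. First, the partite hypergraphs arising in this construction are
\emph{trains}: they are assembled from wagons that meet in a single vertex class. A
cycle needs two edges to cross a wagon, and this is what increases the girth. Second, a
host for a train is obtained by an \emph{extension process}, which enlarges the wagons
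and treats them as edges of an auxiliary hypergraph.

The copies delivered by this process can share entire wagons, and much of~\cite{RR} is
devoted to that difficulty. Here the stronger induction hypothesis pays off. Mixing
survives the passage to a sparse random subfamily of the copies, and in such a subfamily
shared wagons are rare. The price is that the partite construction has to transport
distributions instead of monochromatic copies. This is done in Lemma~\ref{lem:step}.

Some further ingredients have well-known ancestors. Our representations by independent
variables are of the type studied by Aldous~\cite{Al} and Hoover. The use of duality for
transference is explained in~\cite{Go}, and iterated doubling of linear hypergraphs
appears in~\cite{CHPS}. Invariant random expansions of other structures are analysed
in~\cite{AKL,BJM,JT}. Lemma~\ref{lem:free} is a de~Finetti type fact in the spirit
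of~\cite{JT}, and union bounds over all colourings of a host with many copies are used
as in~\cite{AKL}. Apart from textbook probability we quote a Ramsey theorem
from~\cite{EHN}, the weak regularity lemma~\cite{FK}, and, for Theorem~\ref{thm:canon},
the Erd\H{o}s--Rado theorem~\cite{ER}.

\section{Girth considerations}\label{sec:girth}

Until Section~\ref{sec:harvest} all hypergraphs are linear and \emph{directed}: edges
are $k$-tuples of distinct vertices, and distinct edges share at most one vertex. They
are finite unless we say otherwise. A set of vertices is \emph{strong} if it contains
every edge that it meets at least twice. We identify strong sets with the hypergraphs
they induce. An \emph{embedding} is an isomorphism onto a strong set. A \emph{face} is
an edge, a single vertex, or the empty set. Families may have repeated members.

A \emph{join tree} of a family of sets is a tree on this family in which, for every
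vertex, the members containing it form a subtree. A family of strong sets is a
\emph{forest} if it has a join tree in which adjacent members intersect in faces. By
listing the members outwards from a root one sees that this agrees with
Definition~\ref{dfn:forest}. Any two members of a forest intersect in a face, and a leaf
meets the union of the other members in a face.

We shall often \emph{substitute} in a join tree. This means replacing a member $A$ by a
join tree of subsets of $A$, such that the intersection of $A$ with each of its
neighbours lies in one of these subsets, and attaching that neighbour there. The result
is a join tree. So is the result of contracting a member into a neighbour containing it.

\begin{fact}\label{f:faces}
Deleting a face from a forest leaves a forest. Moreover, for $t\ge2$ we have $\gth(H)>t$
if and only if any $t$ faces of $H$ form a forest.
\end{fact}

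\begin{proof}
If the face $\sigma$ is contained in a neighbour, contract it. Otherwise every neighbour
meets $\sigma$ in at most one vertex. Delete $\sigma$, connect the neighbours containing
the same vertex of $\sigma$ by a path, and connect the remaining components arbitrarily.

Distinct edges containing no cycle can be listed so that each meets the union of its
predecessors at most once. Smaller or repeated faces can then be added as leaves.
Conversely, no edge of a cycle could be a leaf.
\end{proof}

\begin{dfn}
Let $\ccA$ be a family of strong sets covering all vertices and edges of $H$. We call
$\ccA$ \emph{$n$-acyclic} if any at most $n$ of its members belong to a forest consisting
of members of $\ccA$ and faces.
\end{dfn}

The same then holds for any $n$ members \emph{or faces}: replace each face by a member
containing it, and add the face as a leaf afterwards. Notice also that if each member of
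an $n$-acyclic family is split into unions of its components, then by substitution the
pieces form an $n$-acyclic family.

\begin{lemma}\label{lem:few}
Let $\ccA$ be an $n$-acyclic family in $H$ whose members have girth greater than $g\ge2$.
Any $t\in[2,n]$ members or faces form a forest together with at most $(t-2)/(g-1)$
further members of $\ccA$. In particular, for $t\le g$ they form a forest themselves, and
$\gth(H)>\min(g,n)$.
\end{lemma}

\begin{proof}
Take a forest containing them with the least possible number $x$ of further members
of~$\ccA$, and delete all further faces. If a further member had degree at most $g$, then
by Fact~\ref{f:faces} we could substitute the forest of its intersections with its
neighbours for it. So these members have degree at least $g+1$. Summing $\deg-2$ over
the tree gives $x(g-1)-t\le-2$.
\end{proof}

\section{Mixing systems}\label{sec:mix}

A \emph{system} for $F$ is a pair $(H,\ccH)$, where $\ccH$ is a nonempty finite family of
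embeddings of $F$ into $H$ whose images cover $H$. Whenever a construction leaves
vertices or edges uncovered, we delete them. The system is $n$-acyclic if the family of
images is. It is \emph{$\eps$-balanced} if it satisfies
Theorem~\ref{thm:main}\ref{it:m2}, and \emph{$\eps$-rich} if $e(H)\le\eps|\ccH|$.

For the induction we need colourings that may depend on random labels. An
\emph{$r$-law} on $H$ is the distribution of a random pair $(\ell,c)$, where
\[
\ell\colon V(H)\cup E(H)\longrightarrow[r]\qquad\text{and}\qquad
c\colon E(H)\longrightarrow[r]\,,
\]
such that the \emph{labels} $\ell(x)$ are independent and uniform. It \emph{induces} the
law of $(\ell\circ\iota,c\circ\iota)$ on $F$, where $\iota\in\ccH$ is chosen uniformly
and independently. Inducing does not increase distances.

A \emph{hierarchy} of height $h$ on a set of edges is a sequence of partitions of this set
into \emph{blocks}, indexed by $0,\dots,h$, each refining the next. The first partition
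consists of single edges and the last has one block. The \emph{flat} hierarchy is the one
of height $1$. With every block $w$ of the $i$-th partition we associate \emph{hidden
variables} $\zeta(i,w)$ and $\zeta(i,w,u)$, where $u$ ranges over the vertices of $w$. They
are uniform in $[0,1]$ and independent of each other and of the labels. We refer to the
unique variable $\zeta(h,w)$ as the \emph{top variable}. An edge $e=(u_1,\dots,u_k)$ lying
in the blocks $w_0,\dots,w_h$ \emph{sees} the list
\[
s(e)=\Bigl(\ell(e),\ell(u_1),\dots,\ell(u_k),\,
\bigl(\zeta(i,w_i),\zeta(i,w_i,u_1),\dots,\zeta(i,w_i,u_k)\bigr)_{0\le i\le h}\Bigr).
\]

\begin{dfn}
A law on a hypergraph with a hierarchy is \emph{regular} if it can be generated by setting
$c(e)=f(s(e))$ for all edges $e$, with one measurable function $f$. A system is
\emph{$(r,\eps)$-mixing} if every $r$-law on its host induces a law at distance at most
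$\eps$ from the set of regular laws. Unless another hierarchy is specified we use the flat
one, and then regular laws are also called \emph{exchangeable}.
\end{dfn}

One uniform variable can generate several independent ones. Hence additional independent
variables can be absorbed into hidden variables seen by the same edges. In particular, the
regular laws form a convex set. For the same reason, mixing for a given alphabet implies
mixing when the labels of all edges, or of all vertices, come from a factor of that
alphabet: add dummy labels, and regard them as hidden. For $k$-partite hypergraphs this
can be done separately in each vertex class. We use these remarks without further comment.

\begin{thm}\label{thm:tech}
For every $n\ge2$, every $F$ with at least one edge, and all $r\ge2$, $\eps>0$ there is an
$n$-acyclic, $(r,\eps)$-mixing, $\eps$-balanced system for $F$.
\end{thm}

We shall need to approximate hidden variables by labels. Let $\Xi=[r]\times[0,1]$ carry
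the uniform measure. A \emph{digit map of order $m$} is a uniformly distributed map
$d\colon\Xi\to[r]\times[m]$ preserving the first coordinate. For a function $G$ on $\Xi^S$
let
\[
\|G\|_\square=\sup\Bigl|\EE\,G(\xi)\prod_{u\in S}h_u(\xi_u)\Bigr|\,,
\]
the supremum being over measurable $h_u\colon\Xi\to[0,1]$. A \emph{kernel}
$K=(K_y)_{y\in\cY}$ is a measurable map from $\Xi^S$ to the distributions on $\cY$.

\begin{lemma}[Frieze and Kannan~\cite{FK}]\label{lem:FK}
For all finite sets $S,\cY$ and all $r,\delta$ there is an $m$ such that for every kernel
$K$ there is a digit map $d$ of order $m$ for which
$\overline K=\EE[K\mid (d(\xi_u))_{u\in S}]$ satisfies
$\|K_y-\overline K_y\|_\square\le\delta$ for all $y\in\cY$. \qed
\end{lemma}

This is the equitable weak regularity lemma, started from the partition by the first
coordinate. If $K_y$ is itself an average of products $\prod_u h_u(\xi_u)$ as above, then we
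even have
\begin{equation}\label{eq:L2}
\|K_y-\overline K_y\|_2^2=\langle K_y-\overline K_y,K_y\rangle\le\delta\,.
\end{equation}

\section{Linear hosts}\label{sec:base}

\begin{prop}\label{prop:base}
For all $F$, $r$, and $\eps$ there is an $(r,\eps)$-mixing system for $F$.
\end{prop}

Throughout this section we assume that the proposition fails for $F$, $r$, and $\eps$.

\subsection{An invariant colouring}

If two hypergraphs intersect in a set that is strong in both of them and on which they
agree, then their union is linear and both are strong in it. We call it their \emph{free
amalgam}. Consequently there is a countable hypergraph $U$, the union of a chain of finite
strong sets, such that whenever a finite strong set $A\subseteq U$ is also strong in a
hypergraph~$A'$, some embedding of $A'$ into $U$ fixes $A$. By a back-and-forth argument
every isomorphism between finite strong subsets of $U$ extends to an automorphism.

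Evans, Hubi\v{c}ka, and Ne\v{s}et\v{r}il~\cite{EHN} proved that every free amalgamation
class of structures with relations and set-valued functions becomes a Ramsey class when
its members are ordered arbitrarily. Add to our hypergraphs the function sending two
vertices to the edge through them, if there is one. Substructures are then strong sets,
and we obtain the following statement, whose undirected case is due to~\cite{BNRR}.

\begin{thm}\label{thm:EHN}
For all ordered hypergraphs $A,B$ and every $p$ there is an ordered hypergraph $C$ such
that for every $p$-colouring of the strong ordered copies of $A$ in $C$ there is a strong
ordered copy of $B$ in which they all have the same colour. \qed
\end{thm}

By separation and compactness there is a finite set of real \emph{test functions} of the
labels and colours of $F$ with two properties. Each has nonpositive expectation under
every exchangeable law, and every law at distance more than $\eps$ from the exchangeable
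laws gives one of them expectation at least $\eps/2$.

\begin{lemma}\label{lem:inv}
There is a random triple $(\Phi,\ell,c)$, where $\Phi$ is a test function and $(\ell,c)$
follows an $r$-law on $U$, whose distribution is invariant under $\mathrm{Aut}(U)$ and
which satisfies
\begin{equation}\label{eq:bad}
\EE\,\Phi(\ell\circ\iota,c\circ\iota)\ge\eps/2
\end{equation}
for every embedding $\iota$ of $F$.
\end{lemma}

\begin{proof}
Fix a finite host $C$. One player chooses an embedding of $F$ into $C$. The other chooses a
test function and a rule assigning a colouring to every labelling, and receives the left
side of~\eqref{eq:bad}. Rational mixed strategies of the first player are systems, and
none of them is mixing. So the minimax theorem yields a random triple on $C$
satisfying~\eqref{eq:bad} for every $\iota$.

Given a hypergraph $A$ and $\delta>0$, let $B$ be an ordered disjoint union of all
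orderings of~$A$. Colour the strong subsets of a large ordered host by approximations to
the distribution of the triple restricted to them. Repeated use of Theorem~\ref{thm:EHN}
gives a copy of $B$ in which this distribution depends, up to $\delta$, only on the ordered
isomorphism type. Choose one of the orderings of $A$ uniformly at random and restrict to
the corresponding part of $B$. We obtain a random triple on $A$ that
satisfies~\eqref{eq:bad} and is invariant up to $\delta$ under all isomorphisms between
strong subsets of $A$. Now let $A$ exhaust $U$, let $\delta\to0$, and pass to a weak limit.
\end{proof}

We work on the probability space of this triple, modulo null sets. For a finite strong set
$A\subseteq U$ let $\cG_A$ be the $\sigma$-algebra of the events that are invariant under
all automorphisms fixing $A$ pointwise.

\begin{lemma}\label{lem:free}
If the strong set $A_1\cup A_2\subseteq U$ is the free amalgam of $A_1$ and $A_2$ over $A$,
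then $\cG_{A_1}$ and $\cG_{A_2}$ are conditionally independent given $\cG_A$.
\end{lemma}

\begin{proof}
Let $G_i$ be $\cG_{A_i}$-measurable with $|G_i|\le1$. Choose in $U$ a free amalgam over $A$
of $A_2$ and $m$ copies of $A_1$, and let $K$ be the average of the corresponding translates
of $G_1$. By invariance, $\EE KG_2=\EE G_1G_2$ and $\EE[K\mid\cG_A]=\EE[G_1\mid\cG_A]$.

Let the automorphism $\gamma$ fix $A$ pointwise. Take a finite strong set containing the
$m$ copies and their images under $\gamma$, amalgamate $m$ further copies of $A_1$ freely
with it over~$A$, and let $K'$ be the corresponding average. The translates of $G_1$ to two
freely amalgamated copies always have the same inner product. Hence $\|K-K'\|_2^2$ and
$\|\gamma K-K'\|_2^2$ are at most $4/m$, and $\|K-\gamma K\|_2\le4/\sqrt m$. The conditional
expectation $\EE[K\mid\cG_A]$ is the element of least norm in the closed convex hull of the
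functions~$\gamma K$, so it is within $4/\sqrt m$ of $K$. Letting $m\to\infty$ we get
$\EE G_1G_2=\EE\bigl[\EE[G_1\mid\cG_A]G_2\bigr]$.
\end{proof}

The algebras of single vertices may be too small for our purposes, so we enlarge them.
Embed into $U$ the disjoint union of a copy $U'$ of $U$ and an infinite set $R$ of isolated
vertices. For finite strong $A\subseteq U'$ put
\[
\cF_A=\bigvee_{R_0\subseteq R\text{ finite}}\cG_{A\cup R_0}
\qquad\text{and}\qquad
\cV_A=\cF_\varnothing\vee\bigvee_{u\in A}\cF_{\{u\}}\,.
\]
For every finite $R_0\subseteq R$, an isomorphism from $A$ to another strong set
$A'\subseteq U'$ extends to an automorphism fixing~$R_0$. Its action on $\cG_{A\cup R_0}$
does not depend on the extension. Thus isomorphisms transport $\cF_A$ to $\cF_{A'}$,
preserving measure and compatibly with restrictions. We may therefore regard every finite
hypergraph as a strong subset of $U'$. By martingale convergence Lemma~\ref{lem:free} holds
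for the algebras~$\cF_A$ too.

\begin{fact}\label{f:sated}
Let $S,S_1,\dots,S_p$ be subsets of a strong set without edges, with $|S\cap S_i|\le1$ for
all $i$. Let $K,K_1,\dots,K_p$ be bounded and measurable with respect to
$\cF_S,\cF_{S_1},\dots,\cF_{S_p}$. If $\EE[K\mid\cV_S]=0$, then $\EE K\prod_iK_i=0$.
\end{fact}

\begin{proof}
Approximate all these functions by conditional expectations involving only a finite set
$R_0\subseteq R$. Some automorphism fixes $S\cup R_0$ and moves the vertices of
$\bigcup_iS_i\setminus S$ into $R$. It fixes the approximation to $K$ and makes the other
approximations $\cV_S$-measurable.
\end{proof}

\subsection{Doubling}

Let $A$ be a hypergraph, $S\subseteq A$ a strong set, and $\sigma_1,\dots,\sigma_m$ faces
of~$A$ meeting $S$ in at most one vertex each. Put $A_0=A$. Let $A_j$ be the free amalgam of
two copies of $A_{j-1}$ over the set $B_j$ of all vertices that project into $\sigma_j$. This
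set is strong, because the projection from $A_{j-1}$ to $A$ maps edges to edges and $A$ is
linear.

In $A_m$ there are $2^m$ copies $S_\omega$ of $S$, indexed by $\omega\in\{0,1\}^m$. The sets
$S_\omega$ and $S_{\omega'}$ share their copy of $u\in S$ if and only if $u\in\sigma_j$ for
all $j$ with $\omega_j\ne\omega'_j$. So for $\omega\ne\omega'$ they share at most one vertex.

\begin{lemma}\label{lem:cube}
Let $K$ be bounded and $\cF_S$-measurable, and let $K_\omega$ be its translate to $S_\omega$.
If $\EE\prod_\omega K_\omega=0$, then $\EE K\prod_jg_j=0$ for all bounded
$\cF_{\sigma_j}$-measurable functions $g_j$.
\end{lemma}

\begin{proof}
Assume $|g_j|\le1$. Let $I_j$ be the expectation of the product of all $2^j$ translates of
$K\prod_{i>j}g_i$ in $A_j$. Write $I_{j-1}=\EE Gh$, where $h$ is the product of the
translates of $g_j$. Since $h$ is $\cF_{B_j}$-measurable, the Cauchy--Schwarz inequality and
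Lemma~\ref{lem:free} give $I_{j-1}^2\le\|\EE[G\mid\cF_{B_j}]\|_2^2=I_j$. So $I_m=0$ implies
$I_0=0$.
\end{proof}

A \emph{face product} on $A$ is a product $\prod_\sigma g_\sigma$ over faces of $A$, where
$g_\sigma$ is bounded and $\cF_\sigma$-measurable.

\begin{lemma}\label{lem:indep}
If $S\subseteq A$ meets every edge at most once and $G$ is a face product on $A$, then
$\EE[G\mid\cF_S]=\EE[G\mid\cV_S]$.
\end{lemma}

\begin{proof}
Let $K$ be the difference of the two sides, and double along all faces of $A$. The union of
the sets $S_\omega$ is strong and has no edges, so Fact~\ref{f:sated} yields
$\EE\prod_\omega K_\omega=0$. By Lemma~\ref{lem:cube} we have $\|K\|_2^2=\EE KG=0$.
\end{proof}

\begin{lemma}\label{lem:edge}
Let $e$ be an edge of $A$, and let $K$ be bounded and $\cF_e$-measurable with
$\EE[K\mid\cV_e]=0$. Then $\EE KG=0$ for every face product $G$ that omits the face $e$.
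\end{lemma}

\begin{proof}
Double along all faces other than $e$. Let $T_j\subseteq A_j$ be the union of the copies
of~$e$, and let $G_j$ be the product of the translates of $K$ to these copies. By
Lemma~\ref{lem:cube} it suffices to show that $\EE G_jh=0$ for every $j$ and every product
$h=\prod_{u\in T_j}h_u$ of bounded $\cF_{\{u\}}$-measurable functions.

For $j=0$ this is the hypothesis. In general $T_j$ is the free amalgam of two copies of
$T_{j-1}$ over the set $S$ of vertices projecting into $e\cap\sigma_j$. This set meets every
edge of $T_{j-1}$ at most once. Split $G_jh$ into two factors, one for each copy, the first
being $G_{j-1}h'$. By Lemma~\ref{lem:indep} and the induction hypothesis,
\[
\EE[G_{j-1}h'\mid\cF_S]=\EE[G_{j-1}h'\mid\cV_S]=0\,.
\]
So Lemma~\ref{lem:free} yields $\EE G_jh=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
Regard $F$ as a strong subset of $U'$. Choose a real random variable $z$ generating
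$\cF_\varnothing$ and real random variables $x_u$, translates of one another, generating the
algebras $\cF_{\{u\}}$. We make three observations.

First, the variables $x_u$ with $u\in F$ are independent and identically distributed
given~$z$. Indeed, apply Lemma~\ref{lem:cube} to $S=\{u\}$ and a function $K$ with
$\EE[K\mid z]=0$, doubling along the other vertices of $F$. The copies of $u$ are distinct and
form a strong set without edges, so $\EE\prod_\omega K_\omega=0$ by Lemma~\ref{lem:free}.

Second, Lemma~\ref{lem:edge} allows us to replace, in the expectation of a face product, the
edge factors $g_e$ one by one by $\EE[g_e\mid\cV_e]$. Hence the pairs $(\ell(e),c(e))$ are
independent given all $x_u$. By invariance, the conditional distribution for
$e=(u_1,\dots,u_k)$ is a fixed function of $(x_{u_1},\dots,x_{u_k})$.

Third, $\ell(u)$ is independent of $z$, and $\ell(e)$ is independent of $\cV_e$. To see this,
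let $h\colon[r]\to\mathbb R$ have mean zero. Lemma~\ref{lem:free} gives
$\|\EE[h(\ell(u))\mid z]\|_2^2=\EE h(\ell(u))h(\ell(u'))=0$ for a suitable $u'\ne u$. For
$h(\ell(e))$ we use Lemma~\ref{lem:cube}, doubling along the vertices of $e$, and recall that
distinct edges have independent labels.

By the first and third observation we can generate $x_u$ from $z$, $\ell(u)$, and a hidden
variable for $u$. By the second and third we can then generate $c(e)$ from
$x_{u_1},\dots,x_{u_k}$, $\ell(e)$, and a hidden variable for $e$. So the conditional law
on $F$ given $z$ is exchangeable. As $\Phi$ is determined by $z$, the left side
of~\eqref{eq:bad} is nonpositive, which is a contradiction.
\end{proof}

\section{The partite construction method}\label{sec:pc}

Fix $n\ge2$. In this section we reduce Theorem~\ref{thm:tech} to a partite lemma for trains.

\subsection{Trains}

A hypergraph is \emph{partite} if its vertex set is split into classes $V_1,\dots,V_k$ and all
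its edges lie in $V_1\times\dots\times V_k$.

\begin{dfn}
A \emph{train} of height $0$ is a single edge. A train of height $h+1$ is a partite hypergraph
$T$, presented as an edge-disjoint union of copies of one train of height~$h$, called its
\emph{wagons}, such that
\begin{enumerate}
\item for some $a\in[k]$, distinct wagons share only vertices of $V_a(T)$, and
\item the vertex sets of the wagons form no $t$-cycle with $2\le t\le n-1$.
\end{enumerate}
The hierarchy of $T$ consists of the hierarchies of its wagons and the block $E(T)$. Mixing
for trains always refers to this hierarchy.
\end{dfn}

A system $(X,\ccT)$ for a train is \emph{suitable} if $X$ is partite, $\gth(X)>n$, and any at
most $n-1$ members of $\ccT$ form a forest. The partite lemma we need reads as follows.
\begin{enumerate}[label=$(P_n)$]
\item \emph{For every train and all $r\ge2$, $\eps>0$ there are two suitable $\eps$-rich
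systems, one of which is $(r,\eps)$-mixing, while the other one is $\eps$-balanced.}
\end{enumerate}

\begin{lemma}\label{lem:P2}
The statement $(P_2)$ holds.
\end{lemma}

\begin{proof}
For $n=2$ all partite systems are suitable, and richness can be achieved by repeating every
member equally often. The train $T$ itself, with the identity, is balanced. Next take an
$(r^k,\eps)$-mixing system $(X,\ccT)$ from Proposition~\ref{prop:base}. Replace each vertex $x$
by $(x,1),\dots,(x,k)$ and each edge $(x_1,\dots,x_k)$ by $((x_1,1),\dots,(x_k,k))$. The
embeddings lift to this partite host. Its $r$-laws are laws on $X$ with vertex labels in
$[r]^k$, and exchangeable laws are regular for every hierarchy. So the lifted system is
$(r,\eps)$-mixing.
\end{proof}

\subsection{Pictures}

Let $(B,\ccB)$ be a system for $F$. A \emph{picture} over it is a system $(\Pi,\ccP)$ for $F$
with a homomorphism from $\Pi$ to $B$ that sends each member of $\ccP$ to a member of~$\ccB$.
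For $b\in E(B)$ the \emph{constituent} $\Pi^b$ is the union of the edges lying over~$b$. It is
partite. Since $B$ is linear and the members of $\ccB$ are strong,
\begin{equation}\label{eq:trace}
\text{other edges meet $\Pi^b$ at most once, and members of $\ccP$ meet it in faces.}
\end{equation}

Suppose that $\Pi^b$ is a train and $(X,\ccT)$ is a suitable system for it. The
\emph{amalgamation}~$\Sigma$ arises from $X$ by extending every member of $\ccT$ to a
\emph{standard copy} of $\Pi$, using new vertices each time. The copies of $F$ in all standard
copies form the family of~$\Sigma$.

\begin{lemma}\label{lem:amalg}
If $\Pi$ is $n$-acyclic, then $\Sigma$ is an $n$-acyclic picture. If $b'\ne b$ and $\Pi^{b'}$ is
a train, then $\Sigma^{b'}$ is a train whose wagons are its parts in the standard copies.
\end{lemma}

\begin{proof}
Standard copies intersect only within $X$. By~\eqref{eq:trace} an edge outside $X$ has at most
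one vertex in $X$. So $\Sigma$ is linear and the standard copies are strong in it.

Consider at most $n$ copies of $F$. If they come from distinct standard copies, then their
intersections with $X$ are faces, which form a forest because $\gth(X)>n$. We attach the copies
to these faces as leaves. Otherwise they come from at most $n-1$ standard copies, and these form
a forest. For each of them, the number of its neighbours plus the number of given copies in it
is at most $n$. So we can substitute for it a forest containing those copies and its
intersections with its neighbours. In both cases we obtain the required forest.

The wagons of $\Sigma^{b'}$ share only vertices over $b\cap b'$, and these lie in one class. If
at most $n-1$ wagons formed a cycle, then each of the corresponding members of $\ccT$ would meet
the others in two vertices of the same class. So none of them could be a leaf of their forest.
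\end{proof}

\subsection{Mixing in partite constructions}

Assume $(P_n)$ and let $b_1,\dots,b_N$ be the edges of~$B$. Let $\Pi_0$ be a disjoint union of
copies of $F$, one over each member of $\ccB$. Its constituents are matchings, that is, trains of
height $1$. We obtain $\Pi_j$ from $\Pi_{j-1}$ by an amalgamation over~$b_j$. By
Lemma~\ref{lem:amalg} this is possible and all $\Pi_j$ are $n$-acyclic.

The edges of $\Pi_j$ over $b_{j+1},\dots,b_N$ are called \emph{late}. They carry a hierarchy of
height $j+1$. For $j=0$ it is flat, and for $j>0$ it is inherited from the standard copies, with
one new block on top. It restricts to the hierarchies of the late constituents. A law on $\Pi_j$
is \emph{good} if the labels and the colours of the late edges can be generated by
$c(e)=f_b(s(e))$, where $b$ is the edge of $B$ below $e$. Nothing is demanded of the other
colours. The good laws form a convex set, and all laws on $\Pi_N$ are good.

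\begin{lemma}\label{lem:step}
Given $\Pi_{j-1}$, $r$, and $\delta>0$, we can choose $\Pi_j$ in such a way that every good
$r$-law on $\Pi_j$ induces on a random standard copy a law within $\delta$ of the good laws
on~$\Pi_{j-1}$.
\end{lemma}

\begin{proof}
Let $T$ be the constituent of $\Pi_{j-1}$ over $b_j$. We take a suitable system $(X,\ccT)$
for~$T$ that is $(rm,\delta/4)$-mixing and sufficiently rich. The number $m$ and the required
richness will depend only on $\Pi_{j-1}$, $r$, and $\delta$.

Realise a good law on $\Pi_j$ together with its hidden variables. By convexity we may condition
on the top variable. For $u\in V(X)$ let $\xi_u\in\Xi$ consist of $\ell(u)$ and the hidden
variable of $u$ in the top block (a dummy, if $u$ is in no late edge). For $\tau\in\ccT$ let
$Y_\tau$ record, for the standard copy extending $\tau$, the labels outside $X$ and the colours
of the late edges of $\Pi_j$. It takes values in a finite set $\cY$ determined by $\Pi_{j-1}$
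and~$r$.

Each $Y_\tau$ is the same function of $\xi\circ\tau$ and of a list $\eta_\tau$ of labels and
hidden variables belonging to this standard copy alone. So given $\xi$ and the labels of $E(X)$,
the $Y_\tau$ are independent with distributions $K(\xi\circ\tau)$, for some kernel $K$ on
$\Xi^{V(T)}$. By~\eqref{eq:trace} every late edge sees at most one $\xi_u$. Hence for fixed
$\eta_\tau$ the indicator of $Y_\tau=y$ is a product of functions of single variables $\xi_u$, and
$K_y$ is an average of such products. Lemma~\ref{lem:FK} and~\eqref{eq:L2} provide a digit map
$d$ of order $m$ such that the expected distance between $K$ and $\overline K$ is at most
$\delta/4$.

Let $p_\tau$ record the digits $d(\xi_u)$, the edge labels, and the edge colours on $\tau(T)$.
Fix $\xi$, the labels of $E(X)$, and, for a moment, an arbitrary colouring of $E(X)$ in place of
the actual one. By Hoeffding's inequality, the empirical distribution of the pairs
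$(p_\tau,Y_\tau)$ is within $\delta/4$ of
\[
\frac1{|\ccT|}\sum_{\tau\in\ccT}\mathbf 1_{p_\tau}\otimes K(\xi\circ\tau)\,,
\]
except with probability $C\exp(-|\ccT|/C)$, where $C$ does not depend on $X$. There are only
$r^{e(X)}$ colourings of $E(X)$. So if $(X,\ccT)$ is rich enough, then with probability at least
$1-\delta/4$ the estimate holds for all of them, and in particular for the actual one.

Thus for uniformly random $\tau$ the pair $(p_\tau,Y_\tau)$ is within $3\delta/4$ of the pair
obtained by sampling $p_\tau$ and then sampling $Y_\tau$ from $\overline K$ at the digits recorded
in $p_\tau$. The digits and the edge labels of $X$ are independent and uniform. By mixing we may
therefore, at a further cost of $\delta/4$, assume that the colours in $p_\tau$ are generated in
a regular way from the digits, the edge labels, and fresh hidden variables.

The resulting distribution can be generated as follows. Sample $\xi$ on $V(T)$, the labels of
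$E(T)$, and $\eta_\tau$. Compute $Y_\tau$ as before, and compute the colours of $T$ from $d(\xi)$,
the edge labels, and the fresh variables. Now absorb the second coordinates of the $\xi_u$, the
corresponding variables of the other vertices, and the fresh variables into the hidden variables
of $\Pi_{j-1}$. This is a representation of the required form. The remaining colours can be
added with their original conditional distribution, which does not increase the distance.
\end{proof}

\begin{lemma}\label{lem:mix}
If $(P_n)$ holds, then for all $F,r,\eps$ there is an $n$-acyclic $(r,\eps)$-mixing system
for~$F$.
\end{lemma}

\begin{proof}
Let $(B,\ccB)$ be $(r,\eps/2)$-mixing, as in Proposition~\ref{prop:base}, and construct the
pictures by Lemma~\ref{lem:step} with $\delta=\eps/(2N)$. A random copy of $F$ in $\Pi_N$ is
obtained by passing to a random standard copy $N$ times and then choosing a random copy of $F$
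in $\Pi_0$. So every law on $\Pi_N$ induces, up to $\eps/2$, the same law on $F$ as a good law
on $\Pi_0$. The latter is given by functions $f_b$ for the flat hierarchy. Setting
$c(b)=f_b(s(b))$ defines a law on $B$, whose restriction to each member of $\ccB$ agrees with the
law on the copy above it. Hence it induces the same law on $F$, and this is within $\eps/2$ of
the exchangeable laws.
\end{proof}

\subsection{Balancing}

The \emph{degree} of an edge in a system is the number of members containing it. A second partite
construction makes the degrees nearly equal.

\begin{prop}\label{prop:pc}
The statement $(P_n)$ implies Theorem~\ref{thm:tech} for this value of $n$.
\end{prop}

\begin{proof}
Let $\delta=\min(\eps/4,1/12)$. We first show that for every train and every $m\ge\delta^{-2}$
there is a suitable system $(X,\ccT)$ with
\begin{equation}\label{eq:deg}
\sum_{e\in E(X)}|\deg(e)-m|\le4\delta\sum_{e\in E(X)}\deg(e)\,.
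\end{equation}
Take a suitable $\delta$-balanced system of average degree $D_0\ge m$, and keep each member
independently with probability $m/D_0$. The new degrees are binomial, so the expected value of the
left side is at most $(2\delta m+\sqrt m)e(X)\le3\delta m\,e(X)$. An outcome obeying this bound has
degree sum at least $(1-3\delta)m\,e(X)$ and satisfies~\eqref{eq:deg}. Deleting uncovered edges
does no harm.

Let $(H,\ccH)$ be given by Lemma~\ref{lem:mix}. It is a picture over itself, and its constituents
are single edges. Choose a common multiple $D$ of the degrees such that
$m_b=D/\deg(b)\ge\delta^{-2}$ for every $b\in E(H)$. Amalgamate successively over all edges $b$,
using systems that satisfy~\eqref{eq:deg} with $m=m_b$. The final picture $H'$ is $n$-acyclic by
Lemma~\ref{lem:amalg}. It is $(r,\eps)$-mixing, because its random member is a random member of a
random copy of $H$.

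The amalgamation over $b$ multiplies $\deg(b)$ by the degrees in $X$, while all other amalgamations
merely duplicate the edges over $b$ with their degrees. Therefore
$\sum|\deg(e)-D|\le4\delta\sum\deg(e)$, the sums being over $E(H')$. Replacing $D$ by the average
degree at most doubles the left side, so $H'$ is $4\delta$-balanced.
\end{proof}

\section{The extension process}\label{sec:ext}

Together with Lemma~\ref{lem:P2} and Proposition~\ref{prop:pc}, the next result proves
Theorem~\ref{thm:tech} by induction on $n$.

\begin{prop}\label{prop:ext}
Let $n\ge3$ and suppose that Theorem~\ref{thm:tech} holds for $n-1$, in all uniformities. Then for
every train $T$ and all $r\ge2$, $\eps>0$ there is a suitable system for~$T$ that is
$(r,\eps)$-mixing, $\eps$-balanced, and $\eps$-rich. In particular, $(P_n)$ holds.
\end{prop}

We argue by induction on the height. Every law on a single edge is regular, so for height $0$ we
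just repeat the identity. From now on let $T$ have $q$ wagons. We identify each of them with a
train $W$, and we let $V_a(T)$ be the class in which they meet.

\subsection{The construction}

Choose $\delta$ small, then $m$ and $C$ large, and finally $\delta'$ small, each in terms of
$T,r,\eps$ and the constants chosen before.
\begin{enumerate}[label=\upshape(\arabic*)]
\item By induction take a suitable system $(X,\ccW)$ for $W$ that is $(rm,\delta')$-mixing,
$\delta'$-balanced, and $\delta'$-rich. By passing to two disjoint copies we can assume
$|V_a(X)|\ge2$.
\item Let $\phi=(\phi_w)$ assign a member of $\ccW$ to every wagon $w$. Define a hypergraph $M_\phi$
with one edge for each wagon. The edge for $w$ is a tuple indexed by $V_a(X)$. For $u\in V_a(w)$ its
entry in position $\phi_w(u)$ is $u$, and all its other entries are new vertices. Then
$\gth(M_\phi)>n-1$. Let $M$ be the disjoint union of all $M_\phi$.
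\item Take an $(n-1)$-acyclic, $(r^{v(X)+e(X)},\delta)$-mixing, $\delta$-balanced system $(N,\ccN)$
for~$M$. By Lemma~\ref{lem:few} we have $\gth(N)>n-1$, and any at most $n-1$ of the sets
$\nu(M_\phi)$, for distinct pairs $(\nu,\phi)$ with $\nu\in\ccN$, form a forest.
\item For every edge $x$ of $N$ take a copy $X_x$ of $X$ whose $a$-th class is identified with the
entries of $x$ and whose other vertices are new. Let $Y$ be the union of these copies.
\end{enumerate}
A pair $(\nu,\phi)$ will be called a \emph{candidate}. If $\nu$ sends the edge of $M_\phi$ for $w$
to $x$, we map $w$ into $X_x$ by $\phi_w$ and say that the candidate \emph{uses} $X_x$ and the
\emph{slot} $(x,\phi_w)\in E(N)\times\ccW$. These maps combine to an injection of $T$ into $Y$, whose
image meets each copy $X_x$ that it uses exactly in the corresponding wagon. An edge with two
vertices in the image has one outside the $a$-th class, and so it lies in a used copy. As the members
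of $\ccW$ are strong, the image is strong as well.

\begin{clm}
We have $\gth(Y)>n$.
\end{clm}

\begin{proof}
A cycle of length at most $n$ cannot stay in one copy of $X$. Cut it into $t\ge2$ maximal runs of
edges from the same copy. Each run starts and ends in the $a$-th class, so it has at least two edges
and $t\le n/2$. The corresponding edges of $N$ form a cyclic sequence in which consecutive terms are
distinct and are linked by distinct vertices. Such a sequence contains a cycle, contrary to
$\gth(N)>n-1$.
\end{proof}

\subsection{Random candidates}

\begin{clm}\label{clm:mix}
Every $r$-law on $Y$ induces on a uniformly random candidate a law within $3\delta$ of the regular
laws on $T$.
\end{clm}

\begin{proof}
Label an edge $x$ of $N$ by the list of all labels of $X_x$ other than those of its $a$-th class, and
colour it by the colouring of $X_x$. This defines a law on $N$. At a cost of $\delta$ we may assume
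that the induced law on $M$ is exchangeable, and by convexity we may condition on its top variable.
So the vertices $u$ of $M$ carry independent elements $\xi_u\in\Xi$, consisting of a label and a
hidden variable. One fixed procedure generates the remaining labels and the colouring of each copy of
$X$ from the $\xi_u$ on its $a$-th class and from private randomness.

The maps $\phi_w$ are independent and uniform, and the new vertices of $M_\phi$ lie in one edge each.
Hence, given $\xi$ on $V_a(T)$, the remaining labels and the colours of distinct wagons are
independent. For a wagon $w$ their distribution is $K(\xi|_{V_a(w)})$, with the same kernel $K$ for
all wagons. Every outcome on $T$ therefore has a probability of the form
\[
\EE\prod_{u\in V_a(T)}h_u(\xi_u)\prod_wK_{y_w}(\xi|_{V_a(w)})\,,
\]
where $h_u$ is the indicator of a value of the label of $u$. Distinct wagons share at most one vertex,
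since $n\ge3$. So replacing one factor $K_y$ by $\overline K_y$ changes this expression by at most
$\|K_y-\overline K_y\|_\square$. By Lemma~\ref{lem:FK} there is a digit map $d$ of order $m$ for which
replacing all factors changes the law on $T$ by at most $\delta$. Notice that $m$ does not depend
on~$X$.

Run the fixed procedure on $X$ itself, and use the digits $d(\xi_u)$ as labels of its $a$-th class.
The law induced on $W$ has uniform digits, and given these its distribution is~$\overline K$. By the
choice of $(X,\ccW)$ it is within $\delta'$ of the regular laws. We replace $\overline K$ in every
wagon by the conditional distribution, given the digits, of such a regular law. This costs at most
$2q\delta'\le\delta$. Now the wagons are coloured by one function, with independent hidden variables.
The only additional inputs are the second coordinates of the digits, and these serve as the hidden
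variables of the vertices in the top block of $T$. So the law we have reached is regular.
\end{proof}

\begin{clm}\label{clm:slot}
The distribution $P$ of the slot used by a random wagon of a random candidate is within $3\delta$ of
the uniform distribution on $E(N)\times\ccW$.
\end{clm}

\begin{proof}
The marginal $P(x)$ is within $\delta$ of uniform, because $(N,\ccN)$ is balanced. Fix $\psi\in\ccW$
and colour $x$ red if $P(x,\psi)>P(x)/|\ccW|$. Under an exchangeable law all edges of $M$ are red with
the same probability. So conditioning on $\phi_w=\psi$ changes the probability that $x$ is red by at
most $2\delta$. In other words,
\[
\sum_{x\text{ red}}\bigl(P(x,\psi)-P(x)/|\ccW|\bigr)\le2\delta/|\ccW|\,.
\]
Summing over $\psi$ we see that $P$ is within $2\delta$ of the distribution $P(x)/|\ccW|$.
\end{proof}

As $(X,\ccW)$ is balanced, it follows that a random edge of a random candidate is within $4\delta$ of
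being uniform in $E(Y)$.

\subsection{Sparsification}

Sample $s=Ce(Y)=Ce(N)e(X)$ candidates independently. Since $Y$ has no isolated vertices, there are at
most $r^{(k+2)e(Y)}$ pairs consisting of a labelling and a colouring of $Y$. By Hoeffding's inequality
and the choice of $C$, the following holds with probability at least $3/4$. For each of these pairs,
the distribution of its restriction to a random sampled candidate is within $\delta$ of the
corresponding distribution for all candidates.

Call a slot \emph{heavy} if its probability under $P$ exceeds $2/(e(N)|\ccW|)$. By
Claim~\ref{clm:slot} the heavy slots have total probability at most $6\delta$. Discard every sampled
candidate that uses a heavy slot or shares a slot with another one. The probability that a given
sample is discarded is at most
\[
6q\delta+\frac{2q^2s}{e(N)|\ccW|}\le6q\delta+2q^2C\delta'\le7q\delta\,.
\]
So with probability at least $1/2$ we discard at most $14q\delta s$ samples. Fix an outcome with both
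properties and let $\ccT$ be the family that remains.

By Claim~\ref{clm:mix} the system $(Y,\ccT)$ is $(r,\eps)$-mixing. It is $\eps$-balanced, as one sees
by considering $2$-colourings of $E(Y)$, and it is $\eps$-rich because $C$ is large. Only an
$O(q\delta)$ proportion of the edges is uncovered, so these properties survive their deletion. The
following claim completes the proof of Proposition~\ref{prop:ext}.

\begin{clm}
Any $t\le n-1$ members $A_1,\dots,A_t$ of $\ccT$ form a forest.
\end{clm}

\begin{proof}
Let $\widehat A_j$ be the union of the copies $X_x$ used by $A_j$. The corresponding sets
$\nu(M_\phi)$ form a forest. So we may assume that each $\widehat A_j$ meets the union of its
predecessors in a copy $X_x$ used by $A_j$ and by one of them, or in at most one vertex.

We build a join tree on the sets $\widehat A_j$ and the used copies of $X$ in $t$ rounds. It starts
with $\widehat A_1$. For $j\ge2$, in the first case we attach $\widehat A_j$ to $X_x$. In the second
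case we choose an earlier copy $X_x$ and a copy $X_{x'}$ used by $A_j$, both containing the common
vertex if there is one, and we attach $X_{x'}$ to $X_x$ and $\widehat A_j$ to $X_{x'}$. At the end of
round $j$ we attach the remaining copies used by $A_j$ to $\widehat A_j$. In the resulting tree the
neighbours of $\widehat A_j$ are exactly the copies it uses, and every $X_x$ has at most $t$
neighbours.

A vertex of $\widehat A_j\setminus A_j$ lies in only one neighbour of $\widehat A_j$. Hence we still
have a join tree after shrinking each $\widehat A_j$ to $A_j$. Now every $X_x$ meets its neighbours in
faces or in members of $\ccW$, and these members are distinct because no slot is used twice. By
Lemma~\ref{lem:few} these at most $n-1$ intersections form a forest, which we substitute for $X_x$.
Finally we contract each member of $\ccW$ into the adjacent set $A_j$ containing it. In the tree that
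remains, adjacent members intersect in faces. Deleting the faces leaves the forest $A_1,\dots,A_t$.
\end{proof}

\section{Harvest}\label{sec:harvest}

We return to undirected hypergraphs.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F^*$ be the disjoint union of all $(k!)^{e(F)}$ directed versions of $F$, and apply
Theorem~\ref{thm:tech} to $F^*$. Forget the directions in the host $H$, and let $\ccH$ consist of the
restrictions of the embeddings to the versions of $F$. This family is $n$-acyclic and
$\eps$-balanced. So~\ref{it:m2} holds and Lemma~\ref{lem:few} gives~\ref{it:m1}.

Given a colouring of $E(H)$, add independent labels. The induced law on $F^*$ is close to an
exchangeable law with some function $f$. Direct every $k$-subset of $\NN$ independently and uniformly
at random, and colour it by $f$, using labels and hidden variables for the flat hierarchy. This random
colouring is symmetric. Its pattern distribution is that of the exchangeable law on a random directed
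version of $F$. Having started with $\eps/2$ in place of $\eps$, we obtain~\ref{it:m3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:turan}]
Choose $N\ge v(F)$ so that every $k$-uniform hypergraph on $N$ vertices with density more than
$\pi(F)+\eps/4$ contains $F$. Put $\delta=\eps/(8N^{v(F)})$ and apply Theorem~\ref{thm:main} with
$n=g$, $r=2$, and $\delta$ in place of $\eps$.

Colour at least $(\pi(F)+\eps)e(H)$ edges red, and consider the symmetric random colouring provided
by~\ref{it:m3}. By~\ref{it:m2} and~\ref{it:m3} it makes each edge red with probability at least
$\pi(F)+\eps/2$. So with probability at least $\eps/4$ the red density on $[N]$ exceeds
$\pi(F)+\eps/4$, and then there is a red copy of $F$. By symmetry a fixed copy is red with probability
at least $2\delta$. Hence at least $\delta|\ccH|$ members of $\ccH$ are red.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:canon}]
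We may assume that $F$ has an edge. By the Erd\H{o}s--Rado theorem~\cite{ER} there is an $N$ such that
every colouring of the ordered $K_N^{(k)}$ is canonical on some $v(F)$ vertices. Put
$\delta=1/(6N^{v(F)})$ and choose $r\ge\max(N^2,e(F)^2/\delta)$. Direct the edges of $F$ increasingly
and take a $g$-acyclic $(r,\delta)$-mixing system $(H,\ccH)$ for it. Lemma~\ref{lem:few} yields
$\gth(H)>g$.

Let $Q$ be the event that the labels of the vertices of $F$ are strictly increasing and the colouring
of $F$ is canonical. Every exchangeable law gives $Q$ probability at least $3\delta$. Indeed, label $N$
vertices at random. With probability at least $1/2$ their labels are distinct. In this case direct all
$k$-sets by increasing labels and colour them by the function generating the law. One of the at most
$N^{v(F)}$ injections of $V(F)$ into these vertices then satisfies $Q$, and the estimate follows by
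symmetry.

For every labelling $\ell$ of $H$ order $V(H)$ by labels, breaking ties arbitrarily. Suppose that each
of these orderings admits a colouring $c_\ell$ with no canonical induced ordered copy of $F$. Choose
$\ell$ uniformly, and compose $c_\ell$ with a uniformly random map from its colours to $[r]$. This
defines an $r$-law on $H$. On a member of $\ccH$ the event $Q$ can occur only if the random map
identifies two of its colours, which has probability at most $e(F)^2/r\le\delta$. This contradicts
mixing, so one of the orderings is as required.
\end{proof}

\end{document}
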